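\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Op}{\mathbb{O}}
\newcommand{\cor}[1]{\langle #1\rangle}
\newcommand{\hole}{{?}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\el}{el}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{Opetopic groupoids as homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Baez and Dolan defined weak $n$-categories as opetopic sets in which pasting diagrams have universal composites. We prove that this definition satisfies the homotopy hypothesis: for every $n\le\infty$, the opetopic $n$-groupoids, meaning the $n$-categories all of whose cells are universal, present the homotopy theory of $n$-types. Such comparisons usually rely on cylinders or cones of the basic shapes, and opetopes are closed under neither construction. We instead record the order in which the cells of a diagram are applied. The complex of these orders shows that the Baez--Dolan slice construction shifts homology by one degree, and we deduce that opetopes form a weak test category. An obstruction theory built from universal cells completes the proof.
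\end{abstract}

\tableofcontents

\section*{Introduction}

\paragraph{Opetopic higher categories.}
The weak $n$-categories of Baez and Dolan~\cite{BD} are made of cells whose source is a tree of lower-dimensional cells and whose target is a single cell. The shapes of these cells are the \emph{opetopes}. Composition is not given as an operation. One asks instead that every pasting diagram be the source of a cell with a universal property, whose target is then a composite of the diagram. The underlying data, called \emph{opetopic sets}, are well understood. They agree with the multitopic sets of Hermida, Makkai and Power~\cite{HMP,ChengFound,ChengCat}, they can be described with polynomial monads~\cite{KJBM}, and they are the polygraphs in which the target of every generator is a generator~\cite{HMZ,HT}. Much less is known about the higher categories themselves.

\paragraph{The homotopy hypothesis.}
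A basic test for a definition of weak $n$-category, which goes back to Grothendieck (see~\cite{Baez}), is that its $n$-groupoids should be equivalent to homotopy $n$-types. It has been passed by Tamsamani's definition~\cite{Tam}, by Henry's regular $\infty$-groupoids~\cite{Henry} and by the models of Chanavat and Hadzihasanovic~\cite{CH}. A recent preprint~\cite{OpenAI} announces it for Grothendieck's globular definition.

For the opetopic definition, Cheng compared the case $n=2$ with bicategories~\cite{ChengBicat}. To our knowledge, the question has remained open for every $n\ge3$. Two earlier results come close. Zawadowski proved that positive opetopes form a test category once contraction maps are added~\cite{Zaw}; this concerns a different presheaf category and does not involve universal cells. Allioux, Finster and Sozeau proved, in an extension of homotopy type theory, that fibrant opetopic types are equivalent to types~\cite{AFS}; there the cells of each shape already form a homotopy type, whereas here they only form a set.

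\paragraph{Limitations of opetopes.}
Two features of the definition keep the standard arguments from applying. First, a comparison between presheaves and spaces usually starts from a cylinder or a cone construction on shapes. The directed cylinder on an arrow is a square with two arrows in its target, and the directed cone on a triangle is a tetrahedron with two triangles in its target. Neither is an opetope. Second, the axioms of Baez and Dolan do not require all horns to have fillers. Apart from the existence of composites, they only concern a recursively defined family of horns whose missing face has a single input.

\paragraph{Ordering the cells of a diagram.}
We deal with the first difficulty by ordering the cells of a diagram. A similar ordering appears in the work of Forest and Mimram~\cite{FM}. They study precategories, where the interchange law is dropped, so that a composite remembers the order in which its generators are applied. A composite then has a unique normal form, as a sequence of generators in context, and a unique universal shape, its \emph{polyplex}. An opetopic diagram is a tree, and has forgotten this order. We put the order back in two ways. Choosing one order shows that the polyplex of a diagram is contractible. Taking all orders together gives a simplicial complex, which is a cone because the cell at the root is always applied last. This yields a homology theory for multicategories which is unchanged when objects are duplicated and is shifted by the slice construction. These two properties replace the missing cones.

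For the second difficulty, we show that the horns singled out by Baez and Dolan suffice to organize the automorphism groups of cells into local systems. Classical obstruction theory then applies.

\paragraph{Properties of opetopic groupoids.}
Our main result is Theorem~\ref{thm:main}: \emph{for every $n\le\infty$, geometric realization induces an equivalence between the homotopy theory of opetopic $n$-groupoids and that of $n$-types}. On the way, we prove that opetopic groupoids are exactly the opetopic sets with the extension property for acyclic inclusions, and that the category of opetopes is a weak test category. None of the comparison theorems cited above is used.

\paragraph{Plan of the paper.}
Section~\ref{sec:sets} recalls opetopic sets and describes their realization, and Section~\ref{sec:groupoids} introduces groupoids. We construct their local systems of homotopy groups in Section~\ref{sec:local} and prove the extension property in Section~\ref{sec:extension}. The next two sections are independent of groupoids: Section~\ref{sec:layers} studies the complex of layerings, and Section~\ref{sec:test} deduces that opetopic sets realize all homotopy types. The two threads are joined in Section~\ref{sec:main}. Section~\ref{sec:directed} discusses what remains open.

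\section{Opetopic sets and their polyplexes}
\label{sec:sets}

We follow the description of opetopes by trees given in~\cite{KJBM}.

\paragraph{Trees and multicategories.}
A \emph{signature} $\Gamma$ with set of colours $C$ is a set of operations, each with an output colour and a finite set of coloured inputs. A \emph{$\Gamma$-tree} is a finite rooted tree with edges labelled by colours and nodes labelled by operations. The incoming edges of a node $p$ are identified with the inputs of its label, respecting colours, and the outgoing edge $\out(p)$ carries the output colour. The root and the leaves are edges, and a node may have no incoming edge. We write $I_c$ for the tree with one edge $c$ and no node, and $\cor q$ for the tree with one node $q$. Trees have no nontrivial automorphisms, and we identify isomorphic ones.

A \emph{multicategory} is a signature in which every tree has a composite, subject to the usual unit and associativity laws. The composite is an operation whose inputs are identified with the leaves and whose output is the colour of the root. Equivalently, a multicategory is a finitary polynomial monad. The $\Gamma$-trees are the operations of the free multicategory $\Fr\Gamma$.

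\paragraph{Opetopic sets.}
An \emph{opetopic set} $X$ consists of sets $X_n$ of \emph{$n$-cells}, for $n\ge0$. A cell $a$ of dimension $n\ge1$ has a target $t(a)\in X_{n-1}$ and a source $s(a)$, which is an $(n{-}1)$-diagram. Diagrams are defined along with cells.
\begin{itemize}
\item A \emph{$0$-diagram} is a $0$-cell, regarded as the label of a single node.
\item For $n\ge1$, the $n$-cells form a signature with colours $X_{n-1}$: the output of $a$ is $t(a)$ and its inputs are the nodes of $s(a)$. An \emph{$n$-diagram} is a tree over this signature.
\item The target $t(T)$ of such a tree is the label of its root. Its source $s(T)$ is an $(n{-}1)$-diagram whose nodes are the leaves of $T$. We have $s(I_f)=\cor f$. If the root node of $T$ is labelled $a$ and carries subtrees $T_p$, then $s(T)$ is obtained from $s(a)$ by substituting $s(T_p)$ for each node $p$.
\end{itemize}
Cells or diagrams of the same dimension are \emph{parallel} when they have the same source and target; in dimension $0$ they always are. The only axiom is that $s(a)$ is parallel to $t(a)$. The substitution $T[S/p]$ of a diagram $S$ for a node $p$ is defined when $S$ is parallel to the label of $p$. It is associative and unital, and preserves sources and targets. Morphisms of opetopic sets are the maps of cells preserving this structure.

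For $n\ge1$, an \emph{$n$-frame} is a pair $(T,f)$ of an $(n{-}1)$-diagram and a parallel cell. A \emph{filler} is a cell with source $T$ and target $f$, written $a\colon T\to f$. We write $a_p$ for the label of a node $p$ of $s(a)$. There is one $0$-frame, which is filled by every $0$-cell.

\paragraph{Opetopes and polyplexes.}
The terminal opetopic set has exactly one filler for each frame, and its cells are the \emph{opetopes}. The \emph{shape} of a cell, diagram or frame is its image in the terminal opetopic set. We use the following known result~\cite{ChengCat,HMZ,HT}.

\begin{theo}
Opetopic sets are the presheaves on a category $\Op$ whose objects are the opetopes, $X(\omega)$ being the set of cells of shape $\omega$. The presheaf represented by an $n$-opetope $\omega$, also written $\omega$, is finite. It has one $n$-cell and no higher cell, and the subobject $\partial\omega$ of its other cells represents the frames of shape $\omega$.
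\end{theo}

The diagrams of a given shape $\tau$ are represented by the \emph{polyplex} $P_\tau$, the colimit of the opetopes labelling the nodes and edges of $\tau$. For an opetope $\omega$ of dimension $n\ge1$, put $\Lambda\omega=P_{s(\omega)}$. The definition of a frame gives a pushout
\begin{equation}
\label{eq:boundary}
\partial\omega=\Lambda\omega\sqcup_{\partial t(\omega)}t(\omega).
\end{equation}
Thus $\Lambda\omega$ is a subobject of $\omega$. The $(n{-}1)$-cells of $\omega$ are its target and the nodes of $s(\omega)$. If $n\ge2$, its $(n{-}2)$-cells are the edges of $s(\omega)$.

The next lemma builds a polyplex by applying its cells one at a time, as in the normal forms of~\cite{FM}.

\begin{lem}
\label{lem:sequential}
Let $\tau$ be the shape of an $n$-diagram, with $n\ge1$. The map $P_{s(\tau)}\to P_\tau$ representing the source operation is a finite composite of pushouts of inclusions $\Lambda\omega\subset\omega$, with $\omega$ of dimension $n$.
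\end{lem}
\begin{proof}
We use induction on the number of nodes. If there is none, the map is an isomorphism. Otherwise, choose a node all of whose incoming edges are leaves. Let $\omega$ be its label, and let $\tau'$ be the tree obtained by removing it. Its outgoing edge becomes a leaf of $\tau'$, hence a node $p$ of $s(\tau')$, and $s(\tau)=s(\tau')[s(\omega)/p]$.

Put $E=P_{s(\tau')}\sqcup_{t(\omega)}\omega$. Since $P_\tau=P_{\tau'}\sqcup_{t(\omega)}\omega$, the map $E\to P_\tau$ is a pushout of $P_{s(\tau')}\to P_{\tau'}$, to which the induction hypothesis applies. A map $E\to X$ is a diagram of shape $s(\tau')$ together with a cell $a$ of shape $\omega$ whose target is the label of $p$. By substituting $s(a)$ for $p$, this is the same as a diagram of shape $s(\tau)$ together with a cell whose source is the subdiagram of shape $s(\omega)$. Hence $E=P_{s(\tau)}\sqcup_{\Lambda\omega}\omega$.
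\end{proof}

\paragraph{Realization.}
Let $\el(X)$ be the category of elements of $X$, let $NX$ be its nerve, and let $|X|$ be the geometric realization of $NX$. These functors preserve colimits, and $|{-}|$ sends inclusions to inclusions of CW complexes. An inclusion $A\subset B$ is \emph{acyclic} when $|A|\to|B|$ is a homotopy equivalence.

\begin{prop}
\label{prop:spheres}
Every $|P_\tau|$ is contractible. For an $n$-opetope $\omega$, the space $|\omega|$ is the cone on $|\partial\omega|$, which is homotopy equivalent to $S^{n-1}$.
\end{prop}
\begin{proof}
The category $\el(\omega)$ is $\el(\partial\omega)$ with a terminal object adjoined, so $|\omega|$ is a cone. Polyplexes of dimension $0$ are points. If those of dimension $n-1$ are contractible, then $\Lambda\omega\subset\omega$ is acyclic for every $n$-opetope, and Lemma~\ref{lem:sequential} gives the claim in dimension $n$. By~\eqref{eq:boundary}, $|\partial\omega|$ is then equivalent to the suspension of $|\partial t(\omega)|$. The boundary of the $0$-opetope is empty, which starts the induction.
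\end{proof}

The skeleta $\sk_nX$ therefore give $|X|$ a cell structure up to homotopy, with one $n$-cell for each element of $X_n$. In particular, the fundamental groupoid on the vertices $X_0$ is generated by the $1$-cells, with one relation $s(a)=t(a)$ for each $2$-cell $a$.

Let $L$ be a local system of groups on $|X|$. For an $n$-cell $a$, we put $L(a)=L(t^n(a))$, the group at its final vertex. Given a face $b$ of $a$, transport along a path in the opetope of $a$ gives an isomorphism $L(b)\to L(a)$, independent of the path. We leave these isomorphisms implicit in sums.

\begin{lem}
\label{lem:cochains}
If $L$ is abelian, the cellular cochains of $|X|$ are $C^n=\prod_{a\in X_n}L(a)$, with differential
\[
(\delta c)(a)=c(t(a))-\sum_p c(a_p).
\]
\end{lem}
\begin{proof}
By naturality, it suffices to compute the cellular boundary of the top cell of an opetope $\omega$. As $\Lambda\omega\subset\omega$ is acyclic, we can orient this cell so that $d\omega=t(\omega)-\sum_pm_p\,p$. In dimension $1$, the augmentation gives $m_p=1$. In higher dimension, we use induction and the equation $dd\omega=0$. The coefficient of the root edge of $s(\omega)$ gives $m_p=1$ for the root node, and the coefficient of an inner edge shows that its two nodes have the same $m_p$.
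\end{proof}

\begin{lem}
\label{lem:horns}
Let $\omega$ have dimension $n\ge2$, and let $H\subset\partial\omega$ be obtained by removing a node $p$ of $s(\omega)$. Then $H\subset\omega$ is acyclic.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:cochains}, $|H|$ has the homology of a point, so we only need it to be simply connected. For $n=2$ it is a polygon with one side removed, and for $n\ge4$ it contains the $2$-skeleton of $\omega$. For $n=3$, we check that the relation given by $p$ follows from the others. Let $w$ be the composite of the incoming edges of $p$. The other nodes show that the root equals $u\cdot\out(p)\cdot v$ and that the composite of the leaves equals $u\cdot w\cdot v$, for some paths $u$ and $v$. The target of $\omega$ equates these two expressions, so $\out(p)=w$.
\end{proof}

\section{Opetopic groupoids}
\label{sec:groupoids}

\paragraph{Punctured niches.}
A \emph{punctured niche} $T[\hole]$ of dimension $m\ge1$ is like an $m$-diagram, except that one node, the \emph{hole}, is labelled by a frame instead of a cell. It still has a source and a target. An \emph{occupant} is a cell $U\colon T[g]\to b$, where $g$ fills the frame of the hole. The node $g$ is the \emph{distinguished} input of $U$. Two kinds of punctured niches, each with two nodes, play a special role.
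\begin{itemize}
\item Let $u\colon S\to d$ be a cell and let $d'$ be parallel to $d$. In $\hole\circ u$, the root node is a hole with frame $(\cor d,d')$, and $u$ is grafted on its input.
\item Let $U\colon T[g]\to b$ be an occupant and let $g'$ be parallel to $g$. In $U\circ\hole$, the root node is $U$, and a hole with frame $(\cor{g'},g)$ is grafted on its distinguished input.
\end{itemize}
The \emph{standard} punctured niches form the smallest class which contains all the $\hole\circ u$, and which contains all the $U\circ\hole$ whenever $U$ is an occupant of one of its members.

\begin{defi}
\label{def:groupoid}
An opetopic set is a \emph{groupoid}, or \emph{$\infty$-groupoid}, when
\begin{itemize}
\item[(G1)] every diagram is the source of a cell;
\item[(G2)] for every standard $T[\hole]$ and every cell $b$ parallel to it, there is an occupant $T[g]\to b$.
\end{itemize}
For finite $n$, it is an \emph{$n$-groupoid} when moreover
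\begin{itemize}
\item[(G3)] every diagram of dimension at least $n$ is the source of exactly one cell.
\end{itemize}
\end{defi}

\begin{rem}
Baez and Dolan call a cell $u$ \emph{universal} when the niches $\hole\circ u$ are \emph{balanced}. A punctured niche is balanced when it has a universal occupant for each possible target, and the niches $U\circ\hole$ are balanced for all its universal occupants $U$. Above dimension $n$, a cell is universal when it is the only one with its source. In an $n$-category, every diagram is the source of a universal cell, and composites of universal cells are universal. When all cells of positive dimension are universal, this recursion unwinds to Definition~\ref{def:groupoid}. Given (G1) and (G3), condition (G2) is automatic in dimensions above $n+1$. In dimension $n+1$ it says that factorizations of $n$-cells are unique, which we take to be part of universality, as in~\cite{ChengBicat}.
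\end{rem}

\paragraph{Homotopy multicategories.}
Until the end of Section~\ref{sec:local}, $X$ is a groupoid. We write $T\Rightarrow f$ when there is a cell $T\to f$, and $a\sim b$ when $\cor a\Rightarrow b$.

\begin{lem}
\label{lem:composite}
The relation $\sim$ is an equivalence relation. For each diagram $T$, the cells $f$ with $T\Rightarrow f$ form one equivalence class $[T]$. We have $[\cor a]=[a]$, and $[T[S/p]]=[T]$ whenever the label of $p$ belongs to $[S]$.
\end{lem}
\begin{proof}
By (G1), $I_a$ is the source of a cell, whose target is a cell $\cor a\to a$. So $\sim$ is reflexive. Applying (G1) to a diagram with two nodes shows that $T\Rightarrow f$ and $S\Rightarrow g$ imply $T[S/p]\Rightarrow f$, when $p$ is labelled $g$. Finally, given cells $u\colon T\to f$ and $v\colon T\to f'$, condition (G2) for $\hole\circ u$ with target $v$ gives $f\sim f'$. The second fact gives transitivity, the first and third give symmetry, and the remaining assertions follow.
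\end{proof}

For $n\ge1$, the classes of $n$-cells thus form a multicategory $h_nX$ with colours $X_{n-1}$. We write $\Hom(T,f)$ for the set of classes of fillers of $(T,f)$, and $\id_f=[I_f]$. The composite of $a$ with $b$ along the input $p$ is written $a\circ_pb$, and we omit $p$ when $a$ has only one input.

\begin{lem}
\label{lem:division}
If $T[\hole]$ is standard, then $[g]\mapsto[T[g]]$ is a bijection from the classes of fillers of the hole to the classes of cells parallel to $T[\hole]$.
\end{lem}
\begin{proof}
Surjectivity is (G2). Given occupants $U\colon T[g]\to b$ and $U'\colon T[g']\to b$, condition (G2) for $U\circ\hole$ with target $U'$ provides a cell $\cor{g'}\to g$.
\end{proof}

\begin{lem}
\label{lem:torsor}
The following hold in $h_nX$.
\begin{enumerate}
\item[(i)] Operations with one input are invertible. The group $\pi(f)=\Hom(\cor f,f)$ acts freely and transitively on every nonempty $\Hom(T,f)$.
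\item[(ii)] If $b\in\Hom(S,g)$ and $p$ is a node of $T$ labelled $g$, then the map $-\circ_pb$ from $\Hom(T,f)$ to $\Hom(T[S/p],f)$ is a bijection.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:division}, for every $u\in\Hom(T,d)$ the map $\gamma\mapsto\gamma\circ u$ is a bijection $\Hom(\cor d,d')\to\Hom(T,d')$. In particular, all operations with one input have left inverses, so they are invertible, and (i) follows. For (ii), choose some $u\in\Hom(T,d)$ by (G1). Composition with $u$ and with $u\circ_pb$ identifies both sets with $\Hom(\cor d,f)$.
\end{proof}

In particular, $h_1X$ is the fundamental groupoid of $|X|$ on the vertices $X_0$.

\section{Homotopy groups are local systems}
\label{sec:local}

The groups $\pi(f)$ of $h_nX$ are attached to $(n{-}1)$-cells. We now move them down to the vertices, one dimension at a time. The uniqueness arguments are of the kind used for representable multicategories~\cite{Hermida}.

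\paragraph{Systems of groups.}
A \emph{$k$-system} $F$ consists of a group $F(f)$ for each $k$-cell $f$, and a homomorphism $F(a,p)\colon F(a_p)\to F(t(a))$ for each $(k{+}1)$-cell $a$ and each input $p$. Given an edge $e$ of a $(k{+}1)$-diagram $T$, we write $F(T,e)$ for the composite of these homomorphisms along the path from $e$ to the root. We require that $F(c,e)=F(T,e)$ for every cell $T\to c$ and every leaf $e$ of $T$.

By Lemma~\ref{lem:composite}, this axiom says that $F(a,p)$ only depends on the class of $a$, that it is the identity when $a$ is an identity, and that
\begin{equation}
\label{eq:system}
F(a\circ_pb,q)=
\begin{cases}
F(a,p)\,F(b,q)&\text{if $q$ is an input of $b$,}\\
F(a,q)&\text{if $q\ne p$ is an input of $a$.}
\end{cases}
\end{equation}

\begin{prop}
\label{prop:descent}
Let $F$ be a $k$-system with $k\ge1$. Suppose that $F(U,p)$ is invertible whenever $U$ is an occupant of a niche $\hole\circ w$ of dimension $k$, with distinguished input $p$. Then there are a $(k{-}1)$-system $G$ and isomorphisms $\theta_f\colon G(t(f))\to F(f)$ such that
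\begin{equation}
\label{eq:descent}
F(a,p)\,\theta_{a_p}=\theta_f\,G(S,\out(p))\end{equation}
for every $(k{+}1)$-cell $a\colon S\to f$ and every node $p$ of $S$.
\end{prop}
\begin{proof}
For each $(k{-}1)$-cell $y$, choose a $(k{+}1)$-cell $\varepsilon_y\colon I_y\to\iota_y$. Its target is a $k$-cell $\iota_y\colon\cor y\to y$. Put $G(y)=F(\iota_y)$.

Let $S$ be a $k$-diagram, let $a\in\Hom(S,f)$, and let $e$ be an edge of $S$ labelled $y$. Form $S^e$ by inserting in $e$ a new node $\nu$ labelled $\iota_y$, so that $S^e[I_y/\nu]=S$. By Lemma~\ref{lem:torsor}(ii), there is a unique $a^e\in\Hom(S^e,f)$ with $a^e\circ_\nu\varepsilon_y=a$. We put
\[
E(a,e)=F(a^e,\nu)\colon G(y)\to F(f).
\]
Consider a composite $a\circ_pb$, where $b$ has source $R$. Each edge $e$ of $S$ or of $R$ gives an edge of $S[R/p]$, which we also call $e$. By uniqueness, $(a\circ_pb)^e$ equals $a^e\circ_pb$ in the first case and $a\circ_pb^e$ in the second. Hence~\eqref{eq:system} gives
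\begin{equation}
\label{eq:edges}
E(a\circ_pb,e)=
\begin{cases}
E(a,e)&\text{if $e$ is an edge of $S$,}\\
F(a,p)\,E(b,e)&\text{if $e$ is an edge of $R$.}
\end{cases}
\end{equation}

For a $k$-cell $w$ and an edge $e$ of $\cor w$, put $\theta_{w,e}=E(\id_w,e)$. When $e$ is the root, we write $\theta_w$ for this map. In that case $(\id_w)^e$ is the class of an occupant of $\hole\circ w$, so $\theta_w$ is invertible. For an input $e$ of $w$, we define $G(w,e)=\theta_w^{-1}\theta_{w,e}$.

Now let $a\colon S\to f$ be a $(k{+}1)$-cell. Applying~\eqref{eq:edges} to $\id_f\circ a$ and to $a\circ_p\id_{a_p}$, we obtain
\begin{align*}
E(a,e)&=\theta_{f,e}&&\text{if $e$ is the root or a leaf of $S$,}\\
E(a,e)&=F(a,p)\,\theta_{a_p,e}&&\text{if $e$ is adjacent to the node $p$.}
\end{align*}
The second equation shows that $E(a,e)=E(a,\out(p))\,G(a_p,e)$ for each incoming edge $e$ of $p$. By induction from the root, $E(a,e)=\theta_f\,G(S,e)$ for every edge $e$. When $e$ is a leaf, this reads $G(f,e)=G(S,e)$, so $G$ is a system. When $e=\out(p)$, it is~\eqref{eq:descent}.
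\end{proof}

\paragraph{The system of homotopy groups.}
Fix $n\ge2$. For an $n$-cell $a$ and an input $p$, Lemma~\ref{lem:torsor}(i) allows us to define $\pi(a,p)\colon\pi(a_p)\to\pi(t(a))$ by
\begin{equation}
\label{eq:slide}
a\circ_p\gamma=\bigl(\pi(a,p)(\gamma)\bigr)\circ a.
\end{equation}
Associativity in $h_nX$ shows that these maps are homomorphisms satisfying~\eqref{eq:system}. They therefore form an $(n{-}1)$-system $\pi$.

\begin{theo}
\label{thm:local}
There are a local system $L$ of abelian groups on $|X|$ and isomorphisms $\pi(f)\cong L(f)$, for $f\in X_{n-1}$, under which $\pi(a,p)$ is transport in the opetope of $a$.
\end{theo}
\begin{proof}
Say that a $k$-system $F$ is \emph{good} when $F(U,p)$ is invertible for every occupant $U$ of a standard niche of dimension $k$, with distinguished input $p$.

The system $F_{n-1}=\pi$ is good. Indeed, let $U\colon T[g]\to b$ be such an occupant. Lemma~\ref{lem:division}, applied to $U\circ\hole$, says that $\gamma\mapsto U\circ_p\gamma$ is a bijection $\pi(g)\to\Hom(T[g],b)$. By~\eqref{eq:slide}, so is $\pi(U,p)$.

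Given a good system $F_k$ with $k\ge1$, Proposition~\ref{prop:descent} provides a system $F_{k-1}$. We check that it is good when $k\ge2$. Let $U\colon T[g]\to b$ occupy a standard niche of dimension $k-1$, with distinguished input $p$. Choose a cell $\cor g\to g$ to fill the hole of $U\circ\hole$, and then an occupant $U'$, with distinguished input $p'$. By~\eqref{eq:descent}, the isomorphism $F_k(U',p')$ is identified with $F_{k-1}(U,p)$.

We end with a $0$-system $F_0$. This is a functor on the groupoid $h_1X$, that is, a local system $L$. The maps $\theta$ identify $F_k(f)$ with $L(f)$. By induction on $k$, equation~\eqref{eq:descent} expresses $F_k(a,p)$ as a composite of transports in faces of the opetope of $a$, so it is transport in this opetope.

Finally, let $\gamma\in\pi(f)$, with its unique input $p$. By~\eqref{eq:slide}, $\pi(\gamma,p)$ is conjugation by $\gamma$. By~\eqref{eq:descent} it is the identity, since $\out(p)$ is the root. Hence the groups are abelian.
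\end{proof}

We write the action of $\pi(f)$ additively from now on. Let $T$ be an $n$-diagram, and let $T'$ be obtained by replacing the label $a$ of each node $p$ by a cell of class $\gamma_p+[a]$. Repeated use of~\eqref{eq:slide} gives
\begin{equation}
\label{eq:addition}
[T']=\sum_p\gamma_p+[T],
\end{equation}
where each $\gamma_p$ is transported to the root within the polyplex of $T$.

\section{Groupoids have the extension property}
\label{sec:extension}

We can now run Eilenberg's obstruction theory~\cite{Eilenberg} inside an opetopic groupoid.

\begin{theo}
\label{thm:extension}
For an opetopic set $X$, the following are equivalent:
\begin{enumerate}
\item[(i)] $X$ is a groupoid;
\item[(ii)] for every acyclic inclusion $A\subset B$, every morphism $A\to X$ extends to $B$.
\end{enumerate}
Moreover, a groupoid satisfies \textup{(G2)} for all punctured niches, standard or not.
\end{theo}
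\begin{proof}
Assume (ii). Extension along $\Lambda\omega\subset\omega$ is (G1). Let $T[\hole]$ be any punctured niche and let $b$ be a parallel cell. If we adjoin to $X$ a new filler $g$ of the hole, then $(T[g],b)$ becomes a map from some $\partial\omega$. This map sends the subobject $H$ of Lemma~\ref{lem:horns} into $X$, and an extension $\omega\to X$ is the required occupant.

Assume (i), and let $\Phi\colon A\to X$ be given. Put $B^n=A\cup\sk_nB$. The functor from the fundamental groupoid of $A$ to that of $B$ is an equivalence and is injective on objects. The functor to $h_1X$ induced by $\Phi$ therefore extends along it. Choosing representatives for the images of the $1$-cells outside $A$ extends $\Phi$ to $B^1$. The image of the frame of each $2$-cell then has a filler, by Lemma~\ref{lem:composite}, so $\Phi$ extends to $B^2$.

Suppose that $\Phi$ is defined on $B^n$, with $n\ge2$. We show that it extends to $B^{n+1}$ after a modification on the $n$-cells outside $A$. This suffices, as each dimension is modified only once.

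Let $L$ be the local system of Theorem~\ref{thm:local} for this $n$. Its pullback to $|B^n|$ extends uniquely to $|B|$, because $B^n$ contains the $2$-skeleton. For an $(n{+}1)$-diagram $\Sigma$ of $B$, define $o(\Sigma)\in L(t(\Sigma))$ by
\[
[\Phi(t(\Sigma))]=o(\Sigma)+[\Phi(s(\Sigma))].
\]
For an $(n{+}1)$-cell $b$, put $o(b)=o(\cor b)$. This element vanishes exactly when the image of the frame of $b$ has a filler. In particular, the cochain $o$ vanishes on $A$.

We claim that $o(\Sigma)$ is the sum of the $o(b)$ over the nodes of $\Sigma$. This is clear when there is no node. Otherwise, let $b$ be the root node, carrying subtrees $\Sigma_p$. The diagram $s(\Sigma)$ is obtained from $s(b)$ by substituting the $s(\Sigma_p)$, and $[\Phi(s(\Sigma_p))]=-o(\Sigma_p)+[\Phi(b_p)]$. Lemma~\ref{lem:composite} and~\eqref{eq:addition} give
\[
[\Phi(s(\Sigma))]=-\sum_po(\Sigma_p)+[\Phi(s(b))]=-\sum_po(\Sigma_p)-o(b)+[\Phi(t(b))].
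\]
The claim follows by induction. For an $(n{+}2)$-cell $\Sigma\to b$, we have $o(b)=o(\Sigma)$, since $b$ and $\Sigma$ are parallel. By Lemma~\ref{lem:cochains}, the claim thus says that $\delta o=0$.

Since $H^{n+1}(|B|,|A|;L)=0$, we have $o=\delta c$ for some $n$-cochain $c$ vanishing on $A$. For each $n$-cell $a$ outside $A$, replace $\Phi(a)$ by a cell of class $-c(a)+[\Phi(a)]$. By~\eqref{eq:addition}, this replaces $o$ by $o-\delta c=0$, and the modified map extends to $B^{n+1}$.
\end{proof}

\section{The complex of layerings}
\label{sec:layers}

The goal of this section is to prove that an opetopic set in which all frames have fillers is contractible. Without cones there is no evident contraction, so we compute homology through multicategories. The complex used here is a variant of the bar construction by trees with levels~\cite{Fresse}, and is closely related to the homology of dendroidal sets~\cite{BN}. The comparison with free resolutions follows the method of Barr and Beck~\cite{BB}.

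\paragraph{Layered trees.}
Let $Q$ be a multicategory with colours $C$. A \emph{$0$-layered tree} is a colour. A \emph{$k$-layered tree}, for $k\ge1$, is an operation together with a $(k{-}1)$-layered tree of the appropriate root colour on each input. Its nodes lie in layers $1,\ldots,k$ and its edges at levels $0,\ldots,k$, counted from the root. Layers may be empty.

Let $K_k(Q)$ be the free abelian group on the $k$-layered trees. These groups form a simplicial abelian group $K(Q)$:
\begin{itemize}
\item $d_0$ deletes the root node and takes the sum of the trees above it;
\item $d_i$ composes layers $i$ and $i+1$, for $0<i<k$;
\item $d_k$ deletes layer $k$;
\item the degeneracies insert a layer of identities.
\end{itemize}
The simplicial identities are the unit and associativity laws of $Q$. We write $H_j(Q)$ for the homology of $K(Q)$.

Let $\bar K(Q)$ be the quotient by the constant simplicial subgroup $\Z[C]$ generated by $K_0(Q)$. Its first homology group is the group $\Ab(Q)$ generated by the operations, modulo the relations saying that the composite of a tree is the sum of its nodes. The long exact sequence of the quotient gives
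\begin{equation}
\label{eq:reduced}
H_1(Q)=\ker\bigl(\Ab(Q)\to\Z[C]\bigr),\qquad H_j(Q)=H_j(\bar K(Q))\quad\text{for $j\ge2$},
\end{equation}
where an operation is sent to its output minus the sum of its inputs.

Given a surjection $r\colon D\to C$, let $Q|D$ be the multicategory with colours $D$ whose operations are those of $Q$, equipped with a lift to $D$ of the colours of their inputs and output.

\begin{lem}
\label{lem:duplicate}
The projection $Q|D\to Q$ induces isomorphisms on all $H_j$.
\end{lem}
\begin{proof}
A layered tree of $Q|D$ is a layered tree of $Q$ with a lift of the label of each edge. A section $\sigma$ of $r$ gives a section of the projection. Given a monotone map $\alpha\colon[k]\to[1]$, apply $\sigma r$ to the labels of the edges at the levels $i$ with $\alpha(i)=0$. This operation is compatible with faces and degeneracies. It thus defines a simplicial homotopy between the identity of $K(Q|D)$ and the map induced by $\sigma r$.
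\end{proof}

\begin{prop}
\label{prop:free}
For a signature $\Gamma$, the homology of $\bar K(\Fr\Gamma)$ is concentrated in degree $1$, where it is $\Ab(\Fr\Gamma)=\Z[\Gamma]$.
\end{prop}
\begin{proof}
Call a set of nodes of a tree \emph{closed} when it contains all the nodes between any of its elements and the root. A $k$-layered tree of $\Fr\Gamma$ is the same as a $\Gamma$-tree $T$ with a chain of closed sets
\[
\emptyset=N_0\subseteq N_1\subseteq\cdots\subseteq N_k,
\]
where $N_k$ consists of all the nodes. It is nondegenerate exactly when the inclusions are strict.

Filter the normalized complex by the number of nodes of $T$. The faces $d_0$ and $d_k$ strictly decrease this number, and an inner face $d_i$ omits $N_i$. The associated graded complex is therefore a direct sum over the trees $T$ with at least one node. Up to a shift and a sign, the summand for $T$ is the augmented chain complex of the poset of nonempty proper closed sets. If $T$ has one node, this poset is empty and contributes $\Z$ in degree $1$. Otherwise it has a least element, consisting of the root node, and the summand is acyclic.
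\end{proof}

\begin{example}
The maximal chains of closed sets, read backwards, are the orders in which the nodes of $T$ can be applied. Suppose that $T$ has a root node $\mu$ carrying two nodes $\alpha$ and $\beta$. The two orders $(\alpha,\beta,\mu)$ and $(\beta,\alpha,\mu)$ give different composites in a free precategory. Here they are the two edges of the contractible poset $\{\mu,\beta\}\supset\{\mu\}\subset\{\mu,\alpha\}$.
\end{example}

\paragraph{The slice construction.}
The \emph{slice} $Q^+$ of Baez and Dolan is the multicategory whose colours are the operations of $Q$ and whose operations are the $Q$-trees. The inputs of a tree are its nodes, its output is its composite, and composition is substitution. By definition, $H_0(Q^+)=\Ab(Q)$.

\begin{prop}
\label{prop:shift}
For $j\ge1$, we have $H_j(Q^+)\cong H_{j+1}(Q)$.
\end{prop}
\begin{proof}
Let $R_m=\Fr^{m+1}Q$ be the standard simplicial resolution of $Q$ by free multicategories, all with colours $C$. Its underlying signature has an extra degeneracy, so the operations of $R_\bullet$ lying over a given operation of $Q$ form a contractible simplicial set. The layered trees of $R_\bullet$ lying over a given layered tree of $Q$ form a finite product of such simplicial sets, with one factor for each node. Hence the total complex of $\bar K(R_\bullet)$ is quasi-isomorphic to $\bar K(Q)$. By Proposition~\ref{prop:free}, we obtain
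\[
H_{j+1}(\bar K(Q))\cong H_j(\Ab(R_\bullet)).
\]

The group $\Ab(R_m)$ is free on the operations of $\Fr^mQ$, which are $m$-fold nested trees. These are exactly the $m$-layered trees of $Q^+$: the root node is the outermost tree with its labels evaluated in $Q$, and the labels themselves give the layered trees on its inputs. Under this identification, the face $d_0$ of $\Ab(R_\bullet)$ takes the sum of the labels of the outermost tree. The inner faces perform substitutions, and $d_m$ evaluates the innermost trees. These are the faces of $K(Q^+)$, so the two chain complexes agree. We conclude by~\eqref{eq:reduced}.
\end{proof}

\begin{theo}
\label{thm:contractible}
If every frame of an opetopic set $X$ has a filler, then $|X|$ is contractible.
\end{theo}
\begin{proof}
The space $|X|$ is nonempty, connected and simply connected, by the fillers in dimensions $0$, $1$ and $2$. It remains to show that $H_{n+1}(|X|)=0$ for $n\ge0$.

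Let $Q_n$ be the multicategory with colours $X_n$ whose operations are the $(n{+}1)$-frames $(T,f)$. The inputs are the nodes of $T$, the output is $f$, and composition is substitution. We have $Q_0=\mathbf1|X_0$, where $\mathbf1$ has one colour and only an identity operation. By hypothesis, the map sending an $(n{+}1)$-cell to its frame is a surjection onto the colours of $Q_n^+$. A $Q_n$-tree whose nodes are lifted to cells is an $(n{+}1)$-diagram, and a lift of its composite is a parallel cell. Therefore
\[
Q_{n+1}=Q_n^+|X_{n+1}.
\]
Since $K(\mathbf1)$ is constant, Lemma~\ref{lem:duplicate} and Proposition~\ref{prop:shift} show by induction on $n$ that $H_j(Q_n)=0$ for all $j\ge1$.

Write $(C_*,d)$ for the cellular chains of $|X|$. All $(n{+}2)$-frames have fillers, so Lemmas~\ref{lem:cochains} and~\ref{lem:duplicate} give
\[
C_{n+1}/dC_{n+2}=H_0(Q_{n+1})\cong H_0(Q_n^+)=\Ab(Q_n).
\]
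This identifies the map to $C_n$ induced by $d$ with the map $\Ab(Q_n)\to\Z[X_n]$ of~\eqref{eq:reduced}. Hence $H_{n+1}(|X|)\cong H_1(Q_n)=0$.
\end{proof}

\section{Opetopes form a weak test category}
\label{sec:test}

The functor $N$ has a right adjoint $N^*$, which sends a simplicial set $Y$ to the presheaf $\omega\mapsto\Hom(N\omega,Y)$. To study it, we use Grothendieck's argument for weak test categories~\cite{Malt}. It relies on Quillen's Theorem~A~\cite{Quillen}: a functor $u\colon I\to J$ is a weak equivalence if all the comma categories $u/j$ are contractible.

\begin{theo}
\label{thm:counit}
For every simplicial set $Y$, the counit $NN^*Y\to Y$ is a weak equivalence.
\end{theo}
\begin{proof}
First let $Z$ be the nerve of a category with a terminal object. A frame of $N^*Z$ is a functor from $\el(\partial\omega)$ to this category. It extends to $\el(\omega)$ by sending the top cell to the terminal object. By Theorem~\ref{thm:contractible}, $\el(N^*Z)$ is contractible.

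Let $\mathcal J$ be the full subcategory of simplicial sets on the $\Delta^m$ and the $N\omega$. All its objects are nerves of categories with a terminal object. Consider the functors
\[
\el(N^*Y)\longrightarrow\mathcal J/Y\longleftarrow\Delta/Y.
\]
Their comma categories over an object $Z\to Y$ are $\el(N^*Z)$ and $\Delta/Z$, which are contractible. Both functors are thus weak equivalences. The objects of $\mathcal J$ being contractible, we obtain weak equivalences over $Y$:
\[
\hocolim_{\el(N^*Y)}N\omega\longrightarrow\hocolim_{\mathcal J/Y}Z\longleftarrow\hocolim_{\Delta/Y}\Delta^m.
\]
The right-hand term maps to $Y$ by a weak equivalence~\cite{BK}, hence so does the left-hand term. The latter map factors through the counit. Its first factor is the canonical map from $\hocolim_{i\in I}\operatorname{nerve}(I/i)$ to the nerve of $I$, for $I=\el(N^*Y)$, which is a weak equivalence for every small category~$I$~\cite{BK}.
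\end{proof}

Taking $Y$ to be the nerve of a small category gives the defining property of weak test categories.

\begin{coro}
The category $\Op$ is a weak test category.
\end{coro}

\section{Opetopic groupoids as homotopy types}
\label{sec:main}

\paragraph{The fundamental groupoid of a space.}
Realization has a right adjoint $\Pi$. For a space $Y$, the cells of $\Pi Y$ of shape $\omega$ are the continuous maps $|\omega|\to Y$. An acyclic inclusion realizes to the inclusion of a deformation retract, so $\Pi Y$ is a groupoid by Theorem~\ref{thm:extension}. Applying Theorem~\ref{thm:counit} to the singular complex of $Y$ shows that the counit $\ev\colon|\Pi Y|\to Y$ is a weak equivalence.

By the triangle identity, the unit $\eta\colon X\to\Pi|X|$ realizes to a homotopy equivalence. It is injective, since distinct cells are distinct objects of $\el(X)$. When $X$ is a groupoid, Theorem~\ref{thm:extension} therefore provides a retraction
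\[
\rho\colon\Pi|X|\to X.
\]
The maps $|\rho|$ and $\ev$ are two retractions onto the deformation retract $|X|$, so they are homotopic relative to $|X|$.

\begin{prop}
\label{prop:fillers}
Let $X$ be a groupoid and let $\varphi\colon\partial\omega\to X$ be a frame. Realization induces a bijection from the classes of fillers of $\varphi$ to the homotopy classes, relative to $|\partial\omega|$, of extensions of $|\varphi|$ to $|\omega|$.
\end{prop}
\begin{proof}
The opetope with source $\cor\omega$ has boundary $\omega\sqcup_{\partial\omega}\omega$, by~\eqref{eq:boundary}. By Proposition~\ref{prop:spheres}, two parallel cells of $\Pi|X|$ are thus related by $\sim$ exactly when they are homotopic relative to their boundary. We must show that $\eta$ is bijective on classes of fillers of $\varphi$.

It is injective because $\rho\eta=\id$. Let $u\colon|\omega|\to|X|$ extend $|\varphi|$, and view it as a cell of $\Pi|X|$. Then $\rho(u)$ fills $\varphi$. The characteristic map $|\omega|\to|\Pi|X||$ of $u$ sends $|\partial\omega|$ into $|X|$. Composing it with the homotopy from $|\rho|$ to $\ev$ shows that $\eta\rho(u)\sim u$.
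\end{proof}

\paragraph{Equivalences.}
A morphism of groupoids $\Phi\colon X\to X'$ is an \emph{equivalence} when it is essentially surjective in all dimensions: for every frame $\varphi$ of $X$ and every filler $b$ of $\Phi(\varphi)$, there is a filler $a$ of $\varphi$ with $\Phi(a)\sim b$.

\begin{prop}
\label{prop:equivalences}
A morphism of groupoids is an equivalence if and only if its realization is a weak homotopy equivalence.
\end{prop}
\begin{proof}
A weak homotopy equivalence is bijective on relative homotopy classes of extensions, so one direction follows from Proposition~\ref{prop:fillers}. Conversely, an equivalence $\Phi$ is bijective on the classes of fillers of each frame; injectivity follows by considering the frames $(\cor a,a')$. In dimension $0$, this gives a bijection on components. Given $k\ge1$ and a vertex $x$, there is a $k$-cell with final vertex $x$, by reflexivity of $\sim$. By Propositions~\ref{prop:spheres} and~\ref{prop:fillers}, the classes of fillers of its frame form a torsor under $\pi_k(|X|,x)$, naturally in $X$. Hence $|\Phi|$ is bijective on $\pi_k$.
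\end{proof}

\paragraph{Truncation.}
Let $X$ be a groupoid and let $n$ be finite. The opetopic set $\tau_nX$ has the same cells as $X$ in dimensions below $n$, and its $n$-cells are the classes of $n$-cells of $X$. An $(n{+}1)$-frame $(T,f)$ has one filler if $[T]=f$, and none otherwise. Every higher frame has exactly one filler. There is a natural morphism $X\to\tau_nX$.

\begin{lem}
\label{lem:truncation}
The opetopic set $\tau_nX$ is an $n$-groupoid. If $|X|$ is an $n$-type, then $X\to\tau_nX$ is an equivalence.
\end{lem}
\begin{proof}
Conditions (G1) and (G3) follow from the construction and Lemma~\ref{lem:composite}. Condition (G2) is automatic in dimensions at least $n+2$, where all the frames involved have fillers. Consider a punctured niche of dimension at most $n+1$ and a parallel cell. These data lift to $X$: choose representatives for the $n$-cells, and then lift the $(n{+}1)$-cells by Lemma~\ref{lem:composite}. By the last assertion of Theorem~\ref{thm:extension}, there is an occupant in $X$, and its image is the one required.

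The condition for being an equivalence holds for frames of dimension at most $n+1$, again by Lemma~\ref{lem:composite}. If $|X|$ is an $n$-type, all higher frames of $X$ have fillers by Proposition~\ref{prop:fillers}, so the condition holds for them too.
\end{proof}

We put $\Pi_n=\tau_n\Pi$ for finite $n$, and $\Pi_\infty=\Pi$. An $\infty$-type is an arbitrary space.

\begin{theo}
\label{thm:main}
Let $0\le n\le\infty$. The functors $|{-}|$ and $\Pi_n$ induce mutually inverse equivalences between the $\infty$-categorical localization of opetopic $n$-groupoids at the equivalences and that of $n$-types at the weak homotopy equivalences. Moreover, every continuous map between the realizations of two $n$-groupoids is homotopic to the realization of a morphism.
\end{theo}
\begin{proof}
In an $n$-groupoid, parallel cells of dimension above $n$ are equal. Its realization is therefore an $n$-type, by the torsor argument of Proposition~\ref{prop:equivalences}. For an $n$-groupoid $X$ and an $n$-type $Y$, we have natural maps
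\[
X\longrightarrow\Pi|X|\longrightarrow\Pi_n|X|
\qquad\text{and}\qquad
Y\longleftarrow|\Pi Y|\longrightarrow|\Pi_nY|.
\]
The first two are equivalences and the last two are weak homotopy equivalences, by Theorem~\ref{thm:counit}, Proposition~\ref{prop:equivalences} and Lemma~\ref{lem:truncation}. Together with Proposition~\ref{prop:equivalences}, this also shows that both functors preserve the maps being inverted. They thus induce inverse equivalences of the localizations.

Finally, given $g\colon|X|\to|X'|$, choose a retraction $\rho'\colon\Pi|X'|\to X'$. The realization of $\rho'\circ\Pi g\circ\eta$ is homotopic to $\ev\circ|\Pi g|\circ|\eta|=g$.
\end{proof}

\section{Toward non-invertible cells}
\label{sec:directed}

Our comparison concerns groupoids only. We do not prove that the $n$-categories of Baez and Dolan, with non-invertible cells allowed, are equivalent to those of the Segal-type models. Sections~\ref{sec:sets}, \ref{sec:layers} and~\ref{sec:test} make no use of invertibility, although the realization they study forgets the direction of cells. Section~\ref{sec:extension} depends on invertibility in an essential way: the classes of fillers of a frame form a torsor, so a wrong choice of fillers can be corrected by a cochain. A directed comparison would need a replacement for this step, together with a version of Theorem~\ref{thm:contractible} for a realization with values in $(\infty,n)$-categories.

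\begin{thebibliography}{99}
\bibitem{AFS} A.~Allioux, E.~Finster and M.~Sozeau. Types are internal $\infty$-groupoids. \emph{LICS}, 2021.
\bibitem{Baez} J.~Baez. An introduction to $n$-categories. In \emph{Category Theory and Computer Science}, LNCS 1290, 1997.
\bibitem{BD} J.~Baez and J.~Dolan. Higher-dimensional algebra III: $n$-categories and the algebra of opetopes. \emph{Adv. Math.} 135, 1998.
\bibitem{BB} M.~Barr and J.~Beck. Homology and standard constructions. In \emph{Seminar on Triples and Categorical Homology Theory}, LNM 80, 1969.
\bibitem{BN} M.~Ba\v si\'c and T.~Nikolaus. Homology of dendroidal sets. \emph{Homology Homotopy Appl.} 19, 2017.
\bibitem{BK} A.~K. Bousfield and D.~M. Kan. \emph{Homotopy Limits, Completions and Localizations}. LNM 304, 1972.
\bibitem{CH} C.~Chanavat and A.~Hadzihasanovic. Semi-strictification of $(\infty,n)$-categories. arXiv:2507.00146.
\bibitem{ChengCat} E.~Cheng. The category of opetopes and the category of opetopic sets. \emph{Theory Appl. Categ.} 11, 2003.
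\bibitem{ChengBicat} E.~Cheng. Opetopic bicategories: comparison with the classical theory. Preprint, 2003.
\bibitem{ChengFound} E.~Cheng. Weak $n$-categories: opetopic and multitopic foundations. \emph{J. Pure Appl. Algebra} 186, 2004.
\bibitem{Eilenberg} S.~Eilenberg. Cohomology and continuous mappings. \emph{Ann. of Math.} 41, 1940.
\bibitem{FM} S.~Forest and S.~Mimram. Free precategories as presheaf categories. arXiv preprint, 2022.
\bibitem{Fresse} B.~Fresse. Koszul duality of operads and homology of partition posets. \emph{Contemp. Math.} 346, 2004.
\bibitem{HMZ} V.~Harnik, M.~Makkai and M.~Zawadowski. Computads and multitopic sets. Preprint, 2008.
\bibitem{Henry} S.~Henry. Regular polygraphs and the Simpson conjecture. arXiv:1807.02627.
\bibitem{Hermida} C.~Hermida. Representable multicategories. \emph{Adv. Math.} 151, 2000.
\bibitem{HMP} C.~Hermida, M.~Makkai and J.~Power. On weak higher dimensional categories I, parts 1--3. \emph{J. Pure Appl. Algebra} 154, 157 and 166, 2000--2002.
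\bibitem{HT} C.~Ho~Thanh. The equivalence between opetopic sets and many-to-one polygraphs. Preprint, 2018.
\bibitem{KJBM} J.~Kock, A.~Joyal, M.~Batanin and J.-F.~Mascari. Polynomial functors and opetopes. \emph{Adv. Math.} 224, 2010.
\bibitem{Malt} G.~Maltsiniotis. \emph{La th\'eorie de l'homotopie de Grothendieck}. Ast\'erisque 301, 2005.
\bibitem{OpenAI} OpenAI. The Grothendieck homotopy hypothesis via elementary expansions. Preprint, github.com/openai/math, September 2026.
\bibitem{Quillen} D.~Quillen. Higher algebraic $K$-theory I. In LNM 341, 1973.
\bibitem{Tam} Z.~Tamsamani. Sur des notions de $n$-cat\'egorie et $n$-groupo\"ide non strictes via des ensembles multi-simpliciaux. \emph{$K$-Theory} 16, 1999.
\bibitem{Zaw} M.~Zawadowski. Positive opetopes with contractions form a test category. Preprint, 2017.
\end{thebibliography}
\end{document}
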